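\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=2.6cm,vmargin=3cm]{geometry}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\F{\mathbb F}\def\PP{\mathbb P}
\def\cal#1{\mathcal{#1}}
\renewcommand\le{\leqslant}\renewcommand\ge{\geqslant}
\DeclareMathOperator{\rk}{rank}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Forms of odd degree]{Forms of odd degree in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $r$ rational forms of odd degrees at most $d$ have a common non-trivial rational zero once they have $(2r)^{d^{C(\log d)^2}}$ variables. For one form this gives the bound $\exp\exp(O((\log d)^3))$ in Birch's theorem, where the previous explicit bounds were iterated towers. We also obtain linear spaces of zeros over any number field, and over totally imaginary fields the degrees may be arbitrary.
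\end{abstract}

\maketitle

\section{Introduction}

In 1957 Birch \cite{Bir57} proved that a system of rational forms of odd degree has a non-trivial rational zero if it involves sufficiently many variables. It is a long-standing problem to give a reasonable bound for this number. Much is known for cubic forms: ten variables suffice for one form by recent work of Bonolis, Browning, Glas and Wang \cite{BBGW}, and $(10r)^5$ suffice for $r$ forms by Schmidt \cite{Sch82}. For general degree $d$ the explicit bounds, due to Wooley \cite{W:Birch}, are of recursive type, and he calls them ``not even astronomical''. Lampert, Snowden and Ziegler \cite{LSZ} have recently shown that $A(d)r^{B(d)}$ variables suffice, with unspecified functions $A$ and $B$. Over totally imaginary fields the theorem holds in all degrees by Brauer \cite{Brauer} and Peck \cite{Peck}, and Wooley \cite{W:loc} has given a bound that is doubly exponential in $d$. In contrast, the circle method needs only exponentially many variables when the form is non-singular and locally soluble \cite{Bir62}. We come close to this without either hypothesis.

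\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K$ be a number field and let $F_1,\dots,F_r\in K[x_1,\dots,x_n]$ be forms of positive degrees at most $d$, where $d\ge2$. Suppose that all the degrees are odd or that $K$ is totally imaginary. If
\[
n\ge (2rm[K:\Q])^{d^{C(\log d)^2}},
\]
then the forms vanish on a common $m$-dimensional subspace of $K^n$.
\end{thm}

There are rational forms, of infinitely many degrees $d$, in $\exp(d^{1-\varepsilon})$ variables that have no non-trivial $5$-adic zero \cite{AK,LM}. Thus for $K=\Q(i)$ the exponent $d^{C(\log d)^2}$ cannot be replaced by $d^{1-\varepsilon}$. We do not know whether it can be replaced by $d^{C}$.

We deduce Theorem~\ref{thm:main} from a statement about rational forms of arbitrary degree. Write $q(y)=\sum y_i^2$. Call a form of degree $e$ \emph{radial} if it equals $cq^{e/2}$ for a constant $c$; for odd $e$ this means that it is zero.

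\begin{thm}\label{thm:rad}
Let $F_1,\dots,F_r\in\Q[x_1,\dots,x_n]$ be forms of positive degrees at most $d$, where $d\ge 2$, and suppose that $n\ge(2rm)^{d^{C(\log d)^2}}$. Then there is an injective linear map $W:\Q^m\to\Q^n$ for which all the forms $F_i(Wy)$ are radial.
\end{thm}

To obtain Theorem~\ref{thm:main}, expand the $F_i$ in a $\Q$-basis of $K$ and apply Theorem~\ref{thm:rad} to the resulting $r[K:\Q]$ rational forms. This settles odd degrees. If $K$ is totally imaginary, use $2m+3$ in place of $m$; then $q$ vanishes on an $m$-dimensional subspace over $K$, by the Hasse--Minkowski theorem.
\medskip

Like \cite{LSZ}, we use relative regularisation \cite{LZ} and solve the forms of high degree on linear spaces on which those of lower degree have been dealt with. The linear spaces come from applying the circle method to the expanded system, as in the work of Brandes \cite{Bra14,Bra16}. The obstacle over $\Q$ is that the odd factor of a reducible odd form may have degree $d-2$. An induction that sets odd factors equal to zero therefore takes about $d/2$ steps, and each step raises the number of equations to a power. We work with auxiliary forms of at most half the degree, which takes only $\log d$ steps. Those of even degree may be definite, so we give them constant values instead of making them vanish. Later auxiliary forms then depend on these constants, and the main task is to preserve real solubility. We achieve this in \S\ref{s:reg} by drawing the auxiliary forms in each range of degrees from a space of polars that depends only on data of lower degree.

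The argument needs bounds for the real and $p$-adic analogues of Theorem~\ref{thm:rad}. The real statement is the Gromov--Milman conjecture, proved by Dol'nikov and Karasev \cite{DK}, and the $p$-adic one follows from Brauer's theorem. The estimates of \cite{DK,W:loc} do not suffice for us, so we prove what is required in \S\ref{s:loc}.

\section{Notation and Setting}

We may assume that $m\ge2$ and $d=2^L\ge4$. Unless otherwise stated, forms have positive degree at most $d$. A form has \emph{level} $l$ if $d/2^{l+1}<\deg\le d/2^l$, so the forms of level $L$ are linear. All implied constants are absolute.

The \emph{rank} of a form $f$ is the codimension of $\{\nabla f=0\}$ over $\C$. It is infinite for a non-zero linear form. Rank is subadditive, it does not increase under linear substitution, and a product has rank at most $2$. The rank of a system of forms is the least rank of a non-trivial complex linear combination of members of equal degree. Having rank at least $s$ is a Zariski open condition. We identify a graded space $U$ of forms with the system given by a homogeneous basis, and write $U\circ W$ for the system of the forms $u(Wy)$.

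\begin{lem}\label{l:rank}
Let $U$ be a system of $R$ forms of rank at least $s$.
\begin{enumerate}[(i)]
\item The coefficients of the $u(\psi y)$, as forms in the entries of the matrix $\psi$, make up a system of rank at least $s$.
\item The gradients of the members of $U$ are linearly dependent only on a set of codimension at least $s-R$.
\item If $R\le M\le s$ and $\psi$ is a general matrix with $M$ columns, then $U\circ\psi$ has rank at least $M-R$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), restrict a non-trivial combination to the matrices $\psi=x\ell$, where $\ell$ is a fixed general row vector. The result is a non-trivial combination of the $u(x)$. For (ii), fix a linear relation. Its component of highest degree shows that it holds in codimension at least $s$, and the relations vary in $\PP^{R-1}$. For (iii), fix $y\ne0$ and a combination $u$ of degree at least $2$. The condition $\psi^T\nabla u(\psi y)=0$ has codimension at least $M$ in $\psi$, whether or not $\nabla u(\psi y)=0$. So for general $\psi$ the pairs $(y,[u])$ satisfying it have dimension less than $R$. Linear forms are trivially dealt with.
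\end{proof}

If $s\ge 2R+2$, then by (ii) and Serre's criterion $U$ defines a normal cone, so it is a regular sequence generating a prime ideal. We also use the following standard fact.
\begin{equation}\label{lead}
\parbox{.86\textwidth}{If the leading forms of $g_1,\dots,g_R$ are a regular sequence generating a prime ideal $\mathfrak p$, then $(g_1,\dots,g_R)$ is prime and the leading forms of its elements lie in $\mathfrak p$.}
\end{equation}

Let $\Phi$ be a symmetric $e$-linear form on $k^N$ with $2\le e\le d$, and let the coordinates be divided into consecutive blocks. We call $\Phi$ \emph{$\sigma$-spread} if two conditions hold. First, an entry of $\Phi$ vanishes unless more than half of its indices lie in the last block that it meets. Second, the blocks can be grouped into $\sigma^d$ consecutive intervals, on each of which $\Phi$ is non-zero. Put $\ker\Phi=\{(h_1,\dots,h_{e-1}):\Phi(h_1,\dots,h_{e-1},\cdot)=0\}$.

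\begin{lem}\label{l:spread}
Let $\Phi$ be $\sigma$-spread. If $k=\C$ and $\Phi$ is the $e$th derivative of a form $f$, then $\rk f\ge2^{-d}\sigma$. If $k=\F_p$, then $\ker\Phi$ has density at most $p^{-\sigma/4^d}$.
\end{lem}

\begin{proof}
For an interval $I$ let $a(I)>e/2$ be the least number of indices in the last block, taken over the non-zero entries supported on $I$. Divide the full interval into $\sigma$ parts, pass to a part with a larger value of $a$ if there is one, and repeat. We reach $I=I_1\cup\dots\cup I_\sigma$ with $a(I_j)=a(I)=a$ for all $j$. In each $I_j$ choose a non-zero entry $(i_{j,1},\dots,i_{j,e})$ whose final $a$ indices, and no others, lie in its last block.

Restrict the $b$th argument of $\Phi$ to the coordinates $i_{1,b},\dots,i_{\sigma,b}$. Since $a>e-a$, the entry $(j_1,\dots,j_e)$ of the restriction vanishes unless the final $a$ indices are equal and the others are no larger. Hence the $j$th equation of its kernel involves only coordinates numbered at most $j$. In the $e-1$ coordinates numbered $j$ it is multi-affine, with a non-zero constant as leading coefficient. So this kernel has codimension at least $\sigma$, and over $\F_p$ it has density at most $(1-(1-1/p)^{e-1})^\sigma\le p^{-\sigma/4^d}$.

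The same bounds follow for $\ker\Phi$. Over $\C$ this holds because we are intersecting cones. Over $\F_p$ the density is the mean value of $e^{2\pi i\Phi/p}$, which cannot decrease when one argument is restricted to a subspace. Finally, $\Phi(h_1,\dots,h_{e-1},\cdot)$ is an alternating sum of $2^{e-1}$ values of $\nabla f$, so $\ker\Phi$ has codimension at most $2^{e-1}\rk f$.
\end{proof}

\section{Application of the circle method}

The following two lemmas are proved in \S\ref{s:loc}, independently of \S\S3--5.

\begin{lem}\label{l:real}
Given $R$ real forms on a Euclidean space of dimension at least $n_\infty=(2Rm)^{d^{O(\log d)}}$, there is an isometric embedding of $\R^m$ on which all of them are radial.
\end{lem}

\begin{lem}\label{l:padic}
Any $r$ forms over $\Q_p$ in at least $(2r)^{d^{O(\log d)}}$ variables have a common non-trivial zero.
\end{lem}

Put $\Lambda(R,m)=(2Rm)^{d^{C_0L}}$, where $C_0$ is a large integer. A graded space $U$ of forms in $M$ variables is \emph{$m$-admissible} if, for some $R\ge\max\{1,\dim U\}$, the system consisting of $U$ and $q$ has rank at least $\Lambda(R,m)$. A linear functional $c$ on $U$ is \emph{even} if it vanishes in odd degrees. Let $\cal V(U,c)$ be the scheme of $M\times m$ matrices $\psi$ satisfying
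\[
q(\psi y)=q(y),\qquad u(\psi y)=c(u)q(y)^{\deg u/2}\quad(u\in U\text{ homogeneous}).
\]
A point is non-singular if the Jacobian of the coefficient equations has full rank there.

\begin{lem}\label{l:circle}
If $U$ is $m$-admissible, then $\cal V(U,c)$ is geometrically integral. Furthermore:
\begin{enumerate}[(i)]
\item If $U$ and $c$ are rational and there is a non-singular real point, then the rational points are Zariski dense.
\item If $U$ and $c$ are defined over $\Q(i)$, then the rational points of the Weil restriction to $\Q$ are Zariski dense.
\item If $U$ is real, then the real even $c$ for which there is a non-singular real point form a non-empty open set.
\end{enumerate}
\end{lem}

\begin{proof}
There are $R'\le(R+1)m^d$ equations, and by Lemma~\ref{l:rank}(i) their leading forms have rank at least $\Lambda=\Lambda(R,m)$. Integrality follows from \eqref{lead}.

We use the following result of Browning and Heath-Brown \cite[Corollary~1.3, Theorem~1.6 and the remarks after Theorem~1.7]{BHB}. Consider $R'$ integral forms of degree at most $d$, and suppose that in each degree their gradients are dependent only in codimension greater than $R'^2d^22^{d-1}$. Then the Hardy--Littlewood formula holds in every box. Its constant is positive if there is a non-singular zero in the interior of the box and over every $\Q_p$.

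Homogenising our equations does not lower their rank, so the theorem applies. By Lemma~\ref{l:rank}(ii), a general rational subspace of dimension $\Lambda-R'$ meets the locus of dependent gradients only at the origin. Lemma~\ref{l:padic} gives a non-trivial $p$-adic zero in this subspace, and it is non-singular. Thus rational points approximate every non-singular real point, which proves (i).

For (ii), apply the same argument to the real and imaginary parts of the equations. Over $\C$ they become two conjugate systems in independent variables, so they have rank at least $\Lambda$. Any non-singular complex point gives a non-singular real point.

For (iii), the matrices at which the Jacobian degenerates have codimension greater than $mn_\infty$. Hence for a general real embedding $\iota:\R^{n_\infty}\to\R^M$ no product $\iota\psi_0$ with $\psi_0$ injective is degenerate. Apply Lemma~\ref{l:real} to the image of $\iota$. Openness follows from the implicit function theorem.
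\end{proof}

\section{Linear spaces on towers}

A graded space $U$ has \emph{rank at least $s$ on} a cone $X$ if $U\circ W$ has rank at least $s$ for some linear map $W$ with image in $X$. In this section $J_l$ is a graded space of forms of level $l$ in $n$ variables, and $X_l$ is the common zero set of $J_l,\dots,J_L$, with $X_{L+1}=\C^n$. We are given multiples $M_l$ of $4$ with $n\ge M_{L+1}^{3d}$, and we suppose that for $j\le l\le L$
\begin{equation}\label{tower}
J_l\text{ has rank at least }M_{l+1}\text{ on }X_{l+1},\qquad M_{l+1}\ge16(\dim J_l+1)(2M_l)^d.
\end{equation}
Let $\cal T_j(a,M)$ be the scheme of $n\times M$ matrices $W$ such that $J_l\circ W=0$ for $l>j$ and $J_j$ vanishes on the span of the first $a$ columns. Write $\cal F_j(a)=\cal T_j(a,a)$, and let $\cal F_{L+1}(a)$ be the space of all $n\times a$ matrices.

\begin{lem}\label{l:tower}
Let $a\le2M_j$ and $a\le M\le M_{j+1}$. Then the equations of $\cal T_j(a,M)$ are a regular sequence generating a prime ideal, and its singular locus has codimension at least $M_j$.
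\end{lem}

\begin{proof}
We use descending induction on $j$. Put $\cal F=\cal F_{j+1}(M)$ and $\lambda=M_{j+1}/4$. The space $J_j$ contributes $R'\le\lambda/4$ equations. Let $Z\subseteq\cal F$ be the cone on which the Jacobian of all the equations fails to have full rank.

A general $W\in\cal F_{j+1}(8\lambda)$ is a smooth point, and it is injective because $n$ is large. Moreover $J_j\circ W$ has rank at least $2\lambda$, by Lemma~\ref{l:rank}(iii), padding with zero columns, and openness. If $\psi$ is an injective $8\lambda\times M$ matrix, then $W\psi$ is a smooth point of $\cal F$, since after a change of basis its equations are among those of $W$. Let $E$ consist of the $W\psi$ with $\psi$ in a general $\lambda$-dimensional space of matrices. Then $\PP E$ lies in the smooth locus of $\PP\cal F$. By Lemma~\ref{l:rank}, $Z\cap E$ has codimension at least $\lambda-2R'$ in $E$.

We claim that $Z$ has codimension at least $\lambda-2R'$ in $\cal F$. Cut $\PP\cal F$ down to dimension $3\lambda-1$ by general hyperplanes containing $\PP E$. The section $S$ misses the singular locus of $\PP\cal F$, which has codimension at least $4\lambda$, and it is smooth off $\PP E$ by Bertini's theorem. It is also smooth along $\PP E$, because the linear forms vanishing on $E$ generate the twisted conormal bundle, whose rank exceeds the number of hyperplanes by $2\lambda$. If $Z$ had codimension $b<\lambda-2R'$, then $Z\cap S$ would contain a subvariety of codimension $b$ in $S$. By the Lefschetz theorem its class is a non-zero multiple of the $b$th power of the hyperplane class. It would therefore meet every $b$-plane in $\PP E$, which is a contradiction.

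It follows that $\cal T_j(a,M)$ has codimension $R'$ in $\cal F$ and is singular in codimension at least $\lambda-3R'\ge M_j$. It is a normal cone, hence integral.
\end{proof}

For an even functional $c$ on $J_j\oplus\dots\oplus J_L$, let $\cal R_j(a,c)$ be the scheme of $n\times a$ matrices $W$ with $u(Wy)=c(u)q(y)^{\deg u/2}$ for all homogeneous $u$ in these spaces. For $a\le M_j$ it is integral by \eqref{lead}. We put $\cal R_{L+1}=\cal F_{L+1}$.

\begin{lem}\label{l:flag}
\begin{enumerate}[(i)]
\item Let $U$ have rank at least $M$ on $X_j$, where $4\mid M$ and $4\dim U\le M\le M_j$. Then a general $W\in\cal R_j(M,c)$ is injective, and the system consisting of $U\circ W$ and $q$ has rank at least $M/4$.
\item Let $a\le M_j$ and $a<M\le M_{j+1}$. Suppose that $W$ is a generic point of $\cal R_{j+1}(M,c)$, that $J_j\circ W$ is $a$-admissible, and that $\psi$ is a generic point of $\cal V(J_j\circ W,c)$. Then $W\psi$ is a generic point of $\cal R_j(a,c)$.
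\end{enumerate}
\end{lem}

\begin{proof}
Both conditions in (i) are open and invariant under scaling, so by \eqref{lead} it suffices to satisfy each of them somewhere on $\cal F_j(M)$. Injectivity holds because $n$ is large. For the rank, Lemma~\ref{l:rank}(iii) gives a matrix with $M/2$ columns on which $U$ has rank at least $M/4$. Append $M/2$ zero columns. A combination that involves $q$ then has rank at least $M/2$.

For (ii), the projection $\cal T_j(a,M)\to\cal F_j(a)$ is surjective, hence generically smooth. So the Jacobian of the equations involving the last $M-a$ columns, taken with respect to those columns, has a maximal minor that is not identically zero on $\cal T_j(a,M)$. By \eqref{lead} this remains true on the integral variety $\cal T$ obtained by inserting the constants $c$. Hence $\cal T$ dominates $\cal R_j(a,c)$. By Witt's theorem, the set of all pairs $(W,\psi)$ with $W\in\cal R_{j+1}(M,c)$, $\psi$ isometric and $W\psi\in\cal R_j(a,c)$ is an image of $\cal T\times SO_M$. It is thus irreducible and dominates $\cal R_j(a,c)$, and our pair is its generic point.
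\end{proof}

\section{Regularisation}\label{s:reg}

We now prove Theorem~\ref{thm:rad}. Let $H$ be the complex span of $F_1,\dots,F_r$. For a subspace $A\subseteq\C^n$ and a graded space $U$, let $\partial_AU$ be the span of the derivatives of $U$ along $A$ of all orders, including zero. Its elements are the \emph{polars} of $U$, and its dimension is at most $(\dim A+1)^d\dim U$. A subscript $l$ denotes the part of level $l$.

Starting from $M_0=m$, $m_1=2$ and $f_0=d$, define recursively
\begin{align*}
p_l&=r(2f_lm_{l+1}+1)^d,& M_{l+1}&=4\Lambda(p_l,M_l),& E_l&=(2p_l+1)p_l(2^dM_{l+1})^d
\end{align*}
for $0\le l\le L$, and
\begin{gather*}
f_l=\Big(1+\sum_{j<l}E_j\Big)\Big(2+2\sum_{j<l}p_j\Big)^{d+1},\\
R_l=r(2f_l)^d(2f_lm_l+1)^{d^2},\qquad m_{l+1}=4\Lambda(R_l,m_l)
\end{gather*}
for $1\le l\le L$. Each of the $O(L)$ steps raises the size to a power $d^{O(\log d)}$. We may therefore assume that $n\ge M_{L+1}^{3d}$.

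\subsection*{Configurations}
We first carry out the construction with generic data, and specialise at the end. A \emph{configuration} is a finite sequence of tuples of complex numbers, each carrying a level in $\{1,\dots,L+1\}$, with the following property. Every tuple is a generic point, over the field generated by all its predecessors, of a geometrically integral variety. This variety is defined over the field generated by those predecessors whose level is at least that of the tuple. Let $\kappa_l$ be the field generated by the tuples of level at least $l$.

There are two kinds of tuples. A \emph{constant} is a new transcendental. The others are links of flags. A \emph{flag ending at level $j$} consists of $n\times m_l$ matrices $W_l$ for $j\le l\le L+1$, where $W_{L+1}=\psi_{L+1}$ and $W_l=W_{l+1}\psi_l$. Its \emph{link} of level $l$ is a pair $(\psi_l',\psi_l'')$ with $\psi_l=\psi_l'+i\psi_l''$. We write $W_l=W_l'+iW_l''$ with $W_l',W_l''$ defined over $\kappa_l$. Some flags ending at level $1$ will be \emph{marked}.

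For $l\ge1$ consider the flags that have a link of level $l$. Let $A_l$ be the span of the columns of their matrices $W_l',W_l''$. For $l\le L$ let $B_l$ be the span of the columns of their matrices $W_{l+1}',W_{l+1}''$. Define $B_0$ in the same way from the marked flags. Then $A_l\subseteq B_l\subseteq A_{l+1}$. The space
\[
P_l=(\partial_{B_l}H)_l\qquad(0\le l\le L)
\]
is defined over $\kappa_{l+1}$.

We also keep graded subspaces $G_l\subseteq P_l$ for $1\le l\le L$, defined over $\kappa_l$ and initially equal to $H_l$. Let $X_l$ be the zero set of $G_l,\dots,G_L$. Let $N_l\subseteq P_l$ consist of the elements that vanish on $X_{l+1}$, and choose a graded complement $U_l$ defined over $\kappa_{l+1}$. Let $J_l\subseteq U_l$ be the projection of $G_l$ along $N_l$. Then $X_l$ is also the zero set of $J_l,\dots,J_L$. We call level $l$ \emph{regular} if $U_l$ has rank at least $M_{l+1}$ on $X_{l+1}$. Level $L$ is always regular.

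Suppose that the levels $l\ge j$ are regular, where $j\ge1$, and that $\dim P_l\le p_l$ and $\dim J_l\le R_l$. Let $c$ be an even functional whose restriction to $J_l$ is defined over $\kappa_l$. We \emph{add a flag ending at level $j$} as follows. Take $\psi'_{L+1},\psi''_{L+1}$ generic. For $l=L,\dots,j$ take $(\psi_l',\psi_l'')$ generic in the Weil restriction of $\cal V(J_l\circ W_{l+1},c)$ from $\kappa_l(i)$ to $\kappa_l$. By Lemma~\ref{l:flag}, each $J_l\circ W_{l+1}$ is $m_l$-admissible and $W_l$ is generic in $\cal R_l(m_l,c)$. Finally, for $j\le l\le L$ replace $G_l$ by
\[
G_l+(\partial_{A_l}(H+J_l))_l,
\]
using the new $A_l$ and the old $J_l$.

This rule has two consequences. First,
\begin{equation}\label{pol}
\text{the forms of level at least $l$ in $\partial_{A_l}H$ vanish on $X_l$.}
\end{equation}
Second, let $v$ lie in the image of the new $W_j$ and let $x$ lie in the new $X_j$. Then
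\begin{equation}\label{shift}
u(v+x)=u(v)\qquad\text{for $u$ in the old spaces $J_l$ with $l\ge j$.}
\end{equation}
Indeed, a Taylor term of positive degree in $x$ either has level $l$ and lies in $G_l$, or has larger level and vanishes by \eqref{pol}.

\subsection*{The procedure}
Certain configurations will be declared to be \emph{stages} $1,2,\dots$, and a superscript $(t)$ refers to stage $t$. While stage $t$ is in force we always choose $U_l\supseteq U_l^{(t)}$. Start with the empty configuration and repeat the following steps.

\begin{enumerate}[(A)]
\item If some level is not regular, let $j$ be the largest such level. Add a flag ending at level $j+1$, with the functional $0$.
\item If all levels are regular, declare the configuration to be the next stage. For $l\ge1$ extend the even functional $c$ of the previous stage to $U_l$. To do so, extend the chosen homogeneous basis over $\kappa_{l+1}$, and give each new element of even degree a new constant of level $l$ as its value. If this is stage $d+1$, stop. Otherwise add a flag ending at level $1$ with the functional $c$, and mark it.
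\item After each flag is added, check whether a non-zero element of some $U_j^{(t)}$ vanishes on $X_{j+1}$. If so, take the least such $t$ and a corresponding $j\ge0$. Cancel the stages from $t$ onwards and unmark their flags. Delete all tuples of level at most $j$ that were added after stage $t$ was declared, and restore $G_l=G_l^{(t)}$ for $l\le j$.
\end{enumerate}

In (C) nothing at the levels above $j$ depends on the deleted tuples, so what remains is a configuration. It contains the former stage $t$ and has the same $P_j$, but $N_j$ is strictly larger.

\begin{lem}
Throughout the procedure at most $f_l$ flags have a link of level $l$, and we have $\dim P_l\le p_l$ and $\dim J_l\le R_l$. The procedure terminates.
\end{lem}

\begin{proof}
We argue by induction on time. There are at most $f_0$ marked flags, and the bound for $P_l$ follows from the bound for the number of flags.

Call a maximal interval of time during which stages $1,\dots,t-1$ stay in force a \emph{$t$-period}. Within it, consider the configurations at which exactly $t-1$ stages are in force. They increase, and so do their spaces $P_j$ and $N_j$. In particular, stage $t$ is cancelled on account of level $j$ at most $p_j$ times.

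We claim that (A) is applied to these configurations at most $E_j$ times with a given $j$. The pair $(P_j,N_j)$ changes at most $2p_j$ times. Suppose that it stays the same during $p_j\sigma^d$ such steps, where $\sigma=2^dM_{j+1}$. Let $v_1,v_2,\dots$ be the first columns of the corresponding matrices $W_{j+1}$. Each is a generic point of the then current $X_{j+1}$. Hence no non-zero form in $U_j$ vanishes at $p_j$ consecutive $v_i$. By \eqref{shift} and backward induction, the span of the $v_i$ lies in the first of these cones $X_{j+1}$. By \eqref{pol}, a monomial of $u(\sum y_iv_i)$ with $u\in U_j$ can occur only if its last variable has exponent greater than $d/2^{j+1}\ge\frac12\deg u$. Lemma~\ref{l:spread} now shows that level $j$ was regular at the first of these steps. This contradiction proves the claim.

By backward induction on $t$, every $t$-period is finite, and so the procedure terminates. Let $g_t$ be the largest number of flags with a link of level $l$ that were added in one $t$-period and are present simultaneously. A cancellation on account of a level $j\ge l$ removes all links of level $l$ added since the stage was declared. Therefore
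\[
g_t\le\sum_{j<l}E_j+\Big(1+\sum_{j<l}p_j\Big)(1+g_{t+1}),\qquad g_{d+2}=0,
\]
and $g_1\le f_l$.

Finally, modulo $N_l$ the space $G_l$ is spanned by polars of $H$ and by derivatives of positive order of at most $f_l$ earlier spaces $J_l$. Here we use that $X_{l+1}$ has only decreased since any surviving link of level $l$ was added. Let $a_e$ be the largest dimension that $J_l$ has had in degree $e$. Then
\[
a_e\le(2f_lm_l+1)^d\Big(r+f_l\sum_{e'>e}a_{e'}\Big),
\]
which gives $\dim J_l\le R_l$.
\end{proof}

\subsection*{The forms of level zero}
Consider the final stages $1,\dots,d+1$, and omit the superscript for the last one. Let $I_t$ be the ideal generated by the $u-c(u)$ with $u\in J_l^{(t)}$ and $1\le l\le L$. The marked flag of stage $t$ puts $J_l^{(t)}$ into $G_l$, so $J_l^{(t)}\subseteq J_l^{(t+1)}$ and $I_t\subseteq I_{t+1}$. By Lemma~\ref{l:tower} the spaces $J_l^{(t)}$ generate the ideal of $X_1^{(t)}$.

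\begin{lem}\label{l:top}
Modulo $I_{d+1}$, every $f\in H$ is congruent to a constant or to a polynomial whose leading form is a non-zero element of $U_0$.
\end{lem}

\begin{proof}
Let $e_t\le d$ be the least degree of a representative of $f$ modulo $I_t$. These numbers do not increase. If $e_{d+1}\ge1$, then $e_t=e_{t+1}=e\ge1$ for some $t$. Take a representative $f'$ modulo $I_t$ of degree $e$, with leading form $f'_e$. This form does not vanish on $X_1^{(t+1)}$, since otherwise its degree could be lowered modulo $I_{t+1}$.

Let $w$ be the first column of $W_1$ in the marked flag of stage $t$. It is a zero of $I_t$. By \eqref{shift}, so is $w+\lambda x$ for all $x\in X_1^{(t+1)}$ and $\lambda\in\C$. Comparing coefficients of $\lambda^e$, we see that $f'_e$ agrees on $X_1^{(t+1)}$ with the part of degree $e$ of $f(w+x)$. That part is a polar of $H$ along $B_0^{(t+1)}$, and by \eqref{pol} it has level $0$. Thus $f_e'$ agrees on $X_1^{(t+1)}$ with a non-zero $u\in U_0^{(t+1)}\subseteq U_0$. Changing $f'$ by an element of $I_{t+1}$, we can make its leading form equal to $u$.
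\end{proof}

By \eqref{lead} these representatives have the least possible degree. Both $H$ and $I_{d+1}$ are stable under $x\mapsto-x$. Choose a basis of $H+\C$ modulo $I_{d+1}$ that is adapted to degree and parity. We obtain polynomials $h_1,\dots,h_{r'}$ over $\kappa_1$, with $r'\le r$, each of them even or odd. Their leading forms are linearly independent elements of $U_0$, and
\begin{equation}\label{span}
F_i\in\langle1,h_1,\dots,h_{r'}\rangle+I_{d+1}\qquad(1\le i\le r).
\end{equation}

\subsection*{Specialisation}
Append further tuples $\chi_{L+1},\dots,\chi_1$, where $\chi_l$ has level $l$. Here $\Sigma_{L+1}=\chi_{L+1}$ is a generic $n\times M_{L+1}$ matrix, $\chi_l$ is a generic point with $M_l$ columns of $\cal V(J_l\circ\Sigma_{l+1},c)$ itself, and $\Sigma_l=\Sigma_{l+1}\chi_l$. By Lemma~\ref{l:flag}, the whole space $U_l\circ\Sigma_{l+1}$ is $M_l$-admissible for $0\le l\le L$, and $\Sigma_1$ is injective.

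Reorder the tuples by decreasing level. Within each level put the constants first and keep the order of the rest. The variety of each tuple is still defined over its predecessors. The total transcendence degree is the sum of the dimensions of these varieties, so each tuple is still generic over its predecessors.

We claim that rational points are Zariski dense in the locus over $\Q$ of every initial segment. It suffices at each step to find a dense set of rational points in the fibres over a dense set of rational points of the base. This is clear at level $L+1$. Suppose that the tuples of level greater than $l$ have been given general rational values. \emph{Since $U_l$ is defined over $\kappa_{l+1}$}, the space $U_l\circ\Sigma_{l+1}$ is now a fixed rational admissible space. By Lemma~\ref{l:circle}(iii) there is a Zariski dense set of rational values of $c$ on $U_l$ for which $\cal V(U_l\circ\Sigma_{l+1},c)$ has a non-singular real point. Constants left over from cancelled stages may be chosen freely. The links of level $l$ are then handled in turn by Lemma~\ref{l:circle}(ii). Whatever general values they receive, $J_l$ is a subspace of $U_l$. Hence $\cal V(J_l\circ\Sigma_{l+1},c)$ has a non-singular real point, and Lemma~\ref{l:circle}(i) handles $\chi_l$. This proves the claim.

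We may thus specialise everything to $\Q$ while preserving \eqref{span}, the injectivity of $\Sigma_1$ and the rank of $U_0\circ\Sigma_1$. The matrix $\Sigma_1$ maps the quadric $q=1$ into the zero set of $I_{d+1}$. Homogenise $h_j(\Sigma_1y)$ by multiplying its lower terms by powers of $q$, and call the result $\tilde h_j$. These forms have degree greater than $2$ and differ from their leading terms by multiples of $q$. Together with $q$ they therefore have rank at least $\Lambda(p_0,m)-2\ge\Lambda(r,m)$.

By Lemma~\ref{l:circle}(iii) and (i), there is a rational isometric $\psi$ with $m$ columns that makes all the $\tilde h_j$ radial. By \eqref{span}, each $F_i(\Sigma_1\psi y)$ is constant on $q(y)=1$, and so it is radial. This proves Theorem~\ref{thm:rad}.

\section{The local problems}\label{s:loc}

The notation of this section is independent of that of \S\ref{s:reg}.

\subsection*{The real place}
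As in \cite{DK}, we combine a Borsuk--Ulam theorem with an averaging identity. We need two results.

The first is due to \"Ozaydin and Volovikov \cite{Vol}. Let $V$ be a real representation of an elementary abelian $\ell$-group with no non-zero fixed vector. Then every equivariant map to $V$ from a finite $(\dim V-1)$-connected complex has a zero.

The second is Kane's theorem \cite[\S5]{Kane}, applied to $SO(m)$. For every $\ell>(m^2+1)^{2d}$ there are $g_1,\dots,g_\ell\in SO(m)$ over which each polynomial of degree at most $d$ in the matrix entries has the same mean as over the whole group. We fix such a prime $\ell\le m^{O(d)}$.

\begin{proof}[Proof of Lemma~\ref{l:real}]
A polynomial $u$ on $(\R^m)^N$ is uniquely a sum $\sum_Su_S$ over subsets $S\subseteq\{1,\dots,N\}$, where $u_S$ has mean zero under rotations of each block in $S$ and is invariant under rotations of the other blocks. Its \emph{width} is the largest $|S|$ that occurs, and this is at most $d$. A form of width $0$ is radial on each block. It therefore suffices to show that forms of width at most $w$ on $(\R^m)^N$ acquire width at most $w/2$ on an isometric copy of $(\R^m)^{N'}$, when $N=N'B$ and $B=(2RmN')^{O(d^2)}$. We then apply this $L+1$ times.

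Index the blocks as $x_{j,t}$ with $j\le N'$ and $t\le B$. Choose weights $a_{j,t}\ge0$ with $\sum_ta_{j,t}^2=1$ and labels $\mu_{j,t}\in\Z/\ell$, and substitute $x_{j,t}=a_{j,t}y_{j,\mu_{j,t}}$. This does not increase the width. The substitutions are parametrised by the $N'$th power of the $B$-fold join of $\Z/\ell$, which is $(B-2)$-connected, and $(\Z/\ell)^{N'}$ acts by shifting labels. Take $B>(R+1)(mN'\ell+1)^d$. The first result then gives a substitution after which our forms and $q$ are invariant under all shifts. In particular $q$ becomes $\ell^{-1}\sum|y_{j,\mu}|^2$.

Now put $y_{j,\mu}=g_\mu y_j$. The composite map is isometric. Consider the components $u_S$ for which $S$ contains exactly one block $(j,\mu)$ for some $j$, and group them into orbits under the shifts in the least such $j$. Each orbit contributes $\sum_\mu P(g_\mu y_j)$, where $P$ has mean zero and has coefficients depending only on $|y_j|^2$ and the other $y_{j'}$. This sum vanishes. Every remaining $S$ involves at most $w/2$ values of $j$.
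\end{proof}

\subsection*{The finite places}
Our argument rests on a minimal model and a comparison of the numbers of all zeros and of singular zeros. For related arguments see \cite{HB,Sch82}.

Fix $p$, let $v$ be the valuation, and put $\gamma=v(d!)$, so that $\gamma\le d$ and $p^\gamma\le2^d$. For a form $u$ of degree $e$ let $\|u\|$ be the largest absolute value of its partial derivatives of order $e$. Its coefficients have size at most $p^\gamma\|u\|$. Call a matrix \emph{$C$-regular} if every primitive $\Z_p$-combination of its rows has an entry of valuation at most $C$. We use Hensel's lemma in the following form. If $j\ge1$, a solution modulo $p^{2C+j}$ with $C$-regular Jacobian is congruent modulo $p^{C+j}$ to an exact solution with $C$-regular Jacobian.

Suppose that a primitive vector $\alpha$ is split into parts $\alpha_e$ with $1\le e\le d$, and let $B\ge0$. The largest $e$ that minimises $v(\alpha_e)-eB$ satisfies
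\begin{equation}\label{gap}
v(\alpha_e)\le dB,\qquad v(\alpha_{e'})>v(\alpha_e)+B\quad(e'>e).
\end{equation}

\begin{lem}\label{l:CW}
There is $\sigma(R)=2^{O(d^2)}R$ with the following property. Let $u_1,\dots,u_R$ be forms of degree at least $2$ with $\|u_i\|\le1$. Suppose that the top derivative of each primitive combination of equal degree is $\sigma(R)$-spread modulo $p$. Add to the $u_i$ arbitrary polynomials with coefficients in $p^{3d^2}\Z_p$. Then the resulting polynomials have an integral zero with $3d^2$-regular Jacobian.
\end{lem}

\begin{proof}
Put $g_i=p^\gamma u_i$, $b=(d+1)\gamma$ and $M=1+Rd(p^{2b+1}-1)/(p-1)\le2^{O(d^2)}R$. By the theorem of Schanuel and Brink \cite{Schanuel,Brink}, any $R$ integral forms of degree at most $d$ in $M$ variables have a non-zero solution modulo $p^{2b+1}$ in $\{0,\dots,p-1\}^M$. Apply this on the span of $M$ random vectors. It follows that the solutions of $g_i\equiv0\pmod{p^{2b+1}}$ have measure at least $p^{-M}$.

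For primitive $\alpha$ choose $e$ by \eqref{gap} with $B=\gamma$, and put $\nu=v(\alpha_e)+\gamma\le b$. Modulo $p^{\nu+1}$, the map $\nabla\sum\alpha_ig_i$ has degree at most $e-1$. Its differences of order $e-1$ are $p^\nu\Phi(h_1,\dots,h_{e-1},\cdot)$, where $\Phi$ is spread. By $e-1$ applications of Cauchy's inequality and Lemma~\ref{l:spread}, it vanishes modulo $p^{\nu+1}$ on a set of measure at most $p^{-\sigma/8^d}$. Take $\sigma>8^d(M+(b+1)R)$ and sum over $\alpha$ modulo $p^{b+1}$. Some solution then has $b$-regular Jacobian. Since $2b+1\le3d^2$, Hensel's lemma completes the proof.
\end{proof}

We turn to Lemma~\ref{l:padic}, for forms $F_1,\dots,F_r\in\Z_p[x_1,\dots,x_n]$. Below, $k$ and $K$ are powers of $2$ not exceeding $d$. Put
\[
C_1=d^3,\quad C_{2k}=9d^3C_k,\quad\beta=2C_d+d^2,\quad\beta_k=2C_d+1+(d+1)\log_2(d/k)\le\beta.
\]
Let $\Theta=2dr$, $T_d=0$, and $\theta_e=1$ for $e>d/2$. For $k=d/2,\dots,1$ define in turn
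\begin{align*}
R_k&=4(T_{2k}+1)^d\,\Theta/\theta_{k+1},& T_k&=T_{2k}+d(\beta R_k+1)R_k\sigma(R_k)^d,\\
\rho_k&=16\beta d(T_k+1)^d\,\Theta/\theta_{k+1},&\theta_e&=\theta_{e+1}/\rho_k\quad(k/2<e\le k).
\end{align*}
Then $\Theta/\theta_1\le(2r)^{d^{O(\log d)}}$, and $\theta_{e+1}\ge\rho_k\theta_e$ for all $e\le k$. We show that $n>4\Theta/\theta_1$ suffices.

Fix a large integer $N$. A \emph{model} consists of an integer $s\ge0$ and a graded $\Z_p$-algebra $A\subseteq\Q_p[x]$. We require $A$ to be generated by finitely many forms of degree at most $d$ and to contain all $p^{-s}x_i$ and $p^{-N}F_i$. Put
\[
D_1=\sum_i p^{-s}\Z_px_i,\qquad D_e=\sum_{0<i<e}A_iA_{e-i}\quad(e\ge2).
\]
Let the finite group $Q_e=A_e/D_e$ have length $\ell_e$ and minimal number of generators $n_e$. The \emph{cost} of the model is $\Theta s+\sum_e\theta_e\ell_e$. Adjoining $p^{-\beta}g$ with $g\in A_e$ raises $\ell_e$ by at most $\beta$ and raises no other length. The least cost $\omega$ is at most $Nr$, as the choice $s=0$ shows.

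Consider the model generated by the $p^{-e-1}A_e$ and the $p^{-s-3}x_i$, with $s+3$ in place of $s$. Its groups are quotients of the $pQ_e$. Hence every model of cost at most $\omega+\Theta$ satisfies
\begin{equation}\label{active}
\sum_e\theta_en_e\le4\Theta.
\end{equation}

Take a basis of $A_1$, and for $e\ge2$ take elements $y_a\in A_e$ that decompose $Q_e$ into cyclic groups of orders $p^{b_a}>1$. Assign to all these elements variables $X_a$, weighted by degree. We obtain \emph{equations} $G_a=g_a(X)-p^{b_a}X_a$, where $g_a$ is an integral weighted form in variables of smaller weight. An integral zero of the equations of degree at most $k$ yields a point $x\in\Q_p^n$ at which $A_1,\dots,A_k$ are integral.

A \emph{frame} $V$ assigns to each $X_a$ an integral form in variables $t$ whose degree is the weight of $X_a$. A point is regarded as a frame in one variable, and $V\oplus V'$ denotes the sum of frames in disjoint variables. The \emph{polars} along $V$ are the coefficients of the monomials in $t$ in the $G_a(V(t)+X)$, as far as they have positive degree in $X$. We write $\tau\cdot X$ for weighted scaling.

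Call a model \emph{$K$-good} if its cost is at most $\omega+\log_2(d/K)$ and if $\sum_{e\le K}\theta_e\ell_e$ cannot be lowered by adjoining forms of degree at most $K$.

\begin{lem}\label{l:model}
In a $K$-good model, the equations of degree at most $K$ have an integral zero with $C_K$-regular Jacobian.
\end{lem}

\begin{proof}
There is nothing to prove for $K=1$, and we use induction. Only the equations of degree at most $K$ and their polars are considered.

\emph{Step 1. Let $k<K$, let $V$ be a frame in at most $T_k$ variables, and let $G=\sum\alpha_aG_a$ be a primitive combination of equations of degree $e\in(k,2k]$. Then there is an integral point at which $v(G)<5d^2C_k$ and all polars along $V$ of degree at most $k$ vanish modulo $p^\beta$.}

Adjoin to $A$ the images of these polars, divided by $p^\beta$. By \eqref{active} this costs at most $4\beta(T_k+1)^d\Theta/\rho_k<\theta_{k+1}/2$. Then adjoin forms of degree at most $k$ so as to minimise $\sum_{e'\le k}\theta_{e'}\ell_{e'}$. The resulting model $A'$ is $k$-good. Its equations $G_a'$ of degree at most $k$ therefore have a zero $z$ with $C$-regular Jacobian, where $C=C_k$.

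Rewrite $G$ in the variables of $A'$ of weight at most $k$ and the variables of $A$ of larger weight. Every integral zero of the $G_a'$ satisfies the required congruences. Suppose that $v(G)\ge5d^2C$ at all of them.

Put $\tau=p^{2C+1}$. By the implicit function theorem there is a vector $\xi(X)$ of integral restricted power series, lying in the ideal generated by the $G_a'(z+\tau\cdot X)/\tau$, such that $z+\tau\cdot X+\xi(X)$ solves all $G_a'=0$. Let $\phi(X)$ be the value of $G$ at this point. Its part of weighted degree $e$ is
\[
\phi_e=\tau^eG+\sum_{a}\sum_{i\ge1}G'_{a,i}B_{a,i},
\]
where $G'_{a,i}$ is the part of degree $i$ of $G'_a(z+X)$ and the $B_{a,i}$ are integral weighted forms of positive degree.

Let $\lambda=p^{\gamma+1}\tau^e$. The $e$th difference of $t\mapsto\phi(t\cdot X)$ at $0$ with step $\lambda$ is $e!\lambda^e(\phi_e(X)+O(\lambda))$. Since $5d^2C\ge\gamma+(e+1)v(\lambda)$, all values of $\phi_e$ are divisible by $\lambda$. Hence its coefficients are divisible by $p\tau^e$.

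Let $A''$ arise from $A'$ by adjoining the images of the $G_{a,i}'/(p\tau^e)$. The images with $i=\deg G'_a$ are zero, so by \eqref{active} this costs at most $4\beta d\Theta/\rho_k<\theta_{k+1}/2$. Since $G$ has image zero, the image of $\phi_e/(p\tau^e)$ lies in $D_e(A'')$. Inspecting the variables of weight $e$, we find that $\sum\alpha_ap^{b_a-1}y_a\in D_e(A'')$. This element is non-zero in $Q_e(A)$, so $\ell_e$ has dropped. We have saved $\theta_e\ge\theta_{k+1}$ at a smaller cost, contradicting the assumption that $A$ is $K$-good.

\emph{Step 2. Construction of frames.}
We construct frames $W_k$ for $k=K/2,\dots,1$. Let $W^{(k)}$ be the sum of those already constructed; it has at most $T_{2k}$ variables. Let $\cal P$ be the $\Z_p$-module spanned by the polars along $W^{(k)}$ of degree in $(k,2k]$. By \eqref{active} its rank is at most $R_k$.

For a frame $V$ let $\cal X(V)$ be the set of frames on which all polars along $W^{(k)}\oplus V$ of degree at most $k$ vanish modulo $p^{\beta_k}$. We have $\cal X(V\oplus V')\subseteq\cal X(V)$, and
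\begin{equation}\label{concat}
V'\in\cal X(V),\quad V''\in\cal X(V\oplus V')\quad\Longrightarrow\quad V'\oplus V''\in\cal X(V).
\end{equation}
Put $\|u\|_V=\max_{V'\in\cal X(V)}\|u(V')\|$. The maximum is attained by a frame in $d$ variables. With $b=\beta_{2k}+\gamma$, let $\cal M(V)$ be the graded lattice spanned by the homogeneous $u\in p^{-b}\cal P$ with $\|u\|_V\le1$. It contains $\cal P$ and grows with $V$.

Choose homogeneous bases $P_i$ of $\cal P$ and $p^{-j_i}P_i$ of $\cal M(V)$. Call $u_i=p^{-j_i}P_i$ \emph{active} if $j_i<b$. Every primitive homogeneous combination $u$ of active forms has $\|u\|_V=1$, since otherwise $u/p\in\cal M(V)$.

Now choose frames $V_{i+1}\in\cal X(V_1\oplus\dots\oplus V_i)$ in $d$ variables each, in groups of $R_k$. As long as $\cal M$ does not change, we can arrange that each such combination $u$ has norm $1$ on some member of each group. Whenever $\cal M$ changes, we choose new bases and start a new group. This happens at most $\beta R_k$ times, so we eventually obtain $\sigma(R_k)^d$ consecutive groups with the same $\cal M$.

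Let $W_k^\circ$ be their sum, let $V$ be the sum of the earlier frames, and put $W_k=V\oplus W_k^\circ$. Then $W^{(k)}\oplus W_k$ has at most $T_k$ variables, and $W_k^\circ\in\cal X(V)$ by \eqref{concat}. A monomial of $u(W_k^\circ)$ of degree at most $k$ in its last block has a coefficient divisible by $p^{\beta_k-b}$, hence by $p$. So the forms $u_i(W_k^\circ)$, with $u_i$ active, satisfy the hypotheses of Lemma~\ref{l:CW}.

\emph{Step 3. An approximate zero.}
Put $\pi=p^{4d^2}$ and $z_{1/2}=0$. For $k=1,2,\dots,K/2$ we find a point
\[
z_k=\zeta_k(h_k),\qquad\text{where}\quad\zeta_k(h)=W_k^\circ(h)+\pi\cdot z_{k/2},
\]
at which all polars along $W^{(k)}$ of degree at most $2k$ vanish modulo $p^{\beta_{2k}}$.

By induction $z_{k/2}\in\cal X(W_k)$, and so $W_k^\circ\oplus z_{k/2}\in\cal X(V)$. Consequently the polars of degree at most $k$ and the inactive $P_i$ vanish modulo $p^{\beta_{2k}}$ on $\zeta_k(h)$, identically in $h$. For active $u_i$, the polynomial $u_i(\zeta_k(h))$ differs from $u_i(W_k^\circ(h))$ by one with coefficients in $p^{3d^2}\Z_p$. Lemma~\ref{l:CW} gives a common zero $h_k$ of these polynomials with $3d^2$-regular Jacobian. The point $z=z_{K/2}$ solves our equations modulo $p^{2C_d+1}$.

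\emph{Step 4. The Jacobian.}
Let $\Gamma=\sum\alpha_aG_a$ with $\alpha$ primitive. Choose $e$ by \eqref{gap} with $B=7d^2C_{K/2}$, put $\nu=v(\alpha_e)$, and let $k<e\le2k$. We have $z=w+\pi^j\cdot\zeta_k(h_k)$, where $w$ is a value of $W^{(k)}$ and $j\le L$.

Consider $\Gamma(w+\pi^j\cdot\zeta_k(h))$ as a polynomial in $h$ modulo $p^{\nu+B+1}$, and note that $\nu+B\le(d+1)B\le C_K<\beta_{2k}$. We may discard the equations of degree greater than $e$, the polars of degree at most $k$ and the inactive $P_i$. What remains is a constant plus $\sum\eta_iu_i(\zeta_k(h))$, summed over active $u_i$, with $\eta_i\in\Z_p$.

The $\eta_i$ belonging to degree $e$ are the coordinates of $\pi^{je}\Gamma_e$, where $\Gamma_e$ is the part of $\Gamma$ of degree $e$. By Step~1 we have $\|\Gamma_e\|_V\ge p^{-\nu-5d^2C_k-\gamma}$. So some $\eta_i$ has valuation at most $\nu+5d^2C_k+\gamma+4Ld^3\le\nu+B-3d^2$. By the choice of $h_k$, the gradient in $h$ at $h_k$ has an entry of valuation at most $\nu+B\le C_K$. The same is then true of $\nabla\Gamma(z)$. Hence the Jacobian at $z$ is $C_K$-regular, and Hensel's lemma completes the proof.
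\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:padic}]
Take a model of least cost. It is $d$-good and has $s\le N/(2d)$. Let $z$ be the zero given by Lemma~\ref{l:model}, and put $C=C_d$. We can choose the basis of $A_1$ so that $n-n_1$ of its members lie in $D_1$. By \eqref{active}, $n-n_1$ exceeds the number of equations. So the Jacobian at $z$ annihilates a primitive vector $z_0$ supported on these coordinates. By Hensel's lemma there is a second zero congruent to $z+p^{C+1}z_0$ modulo $p^{C+2}$.

One of the two zeros yields $x\in\Q_p^n$ with $|x|\ge p^{-s-C-1}$ and $|F_i(x)|\le p^{-N}$. Rescaling, we obtain a primitive vector at which all $|F_i|\le p^{-N/2+d(C+1)}$. As $N$ is arbitrary, compactness gives a non-trivial zero.
\end{proof}

\end{document}
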